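\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{paralist}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\CC}{C}
\DeclareMathOperator{\Tot}{Tot}
\newcommand{\RH}{\widetilde{\HH}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Field}{\mathrm{k}}
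\newcommand{\GG}{\mathbf{G}}
\newcommand{\Tits}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\arxiv}[1]{\href{https://arxiv.org/abs/#1}{\texttt{arXiv:#1}}}

\title{Sharp homological vanishing for the Steinberg representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\vspace{-24pt}
\begin{abstract}
\noindent
Let $\GG$ be a connected reductive group of semisimple rank $r$ over an arbitrary field $\Field$. We show that the homology of $\GG(\Field)$ with coefficients in its Steinberg representation is zero in all degrees less than $r$. The range is optimal: the homology in degree $r$ is nonzero whenever $\Field$ is not algebraic over a finite field.
\end{abstract}

\section{Introduction}

Fix a field $\Field$ and a connected reductive $\Field$-group $\GG$ of semisimple $\Field$-rank $r$. Ordered by reverse inclusion, the proper parabolic $\Field$-subgroups of $\GG$ are the simplices of an $(r-1)$-dimensional complex $\Tits_{\GG}(\Field)$, the Tits building. By the Solomon--Tits theorem, its reduced homology is free and concentrated in degree $r-1$. For a commutative ring $R$, the $\GG(\Field)$-module
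\[
\St_{\GG}(\Field;R)=\RH_{r-1}(\Tits_{\GG}(\Field);R)
\]
is called the \emph{Steinberg representation}.

The groups $\HH_i(\GG(\Field);\St_{\GG}(\Field;R))$ measure how far the homology of $\GG(\Field)$ is from being determined by its parabolic subgroups. Ash--Putman--Sam \cite[Theorem 1.1]{APS} proved that for the split classical groups they vanish when $i$ is at most about $r/2$. Miller--Patzt--Putman \cite[Theorem B]{MPP} later obtained a vanishing range for every reductive group. For an irreducible root system, their range is again at most about $r/2$. We prove that vanishing continues all the way up to the rank.

\begin{theorem}\label{theorem:vanishing}
Let $\GG$ be a connected reductive group of semisimple $\Field$-rank $r$ over a field $\Field$, and let $R$ be a commutative ring. Then
\[
\HH_i(\GG(\Field);\St_{\GG}(\Field;R))=0 \quad\text{for all } i<r.
\]
\end{theorem}

The next theorem shows that this cannot be improved for any root system. It involves an explicit positive integer $d(\GG)$, defined in \eqref{eqn:d}, that depends only on the relative root system and its multiplicities. For instance, $d(\SL_n)=n\cdot n!$.

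\begin{theorem}\label{theorem:sharp}
Let $\GG$ be a connected reductive group of semisimple $\Field$-rank $r$ over a field $\Field$.
\begin{compactenum}[\indent\rm 1.]
\item If $\Field$ is not algebraic over a finite field, then $\HH_r(\GG(\Field);\St_{\GG}(\Field;\Z))\otimes\Q\neq 0$.
\item If $\Field=\F_q$ and $q-1$ does not divide $d(\GG)$, then $\HH_r(\GG(\Field);\St_{\GG}(\Field;\Z))\neq 0$.
\end{compactenum}
\end{theorem}

Here is how the vanishing ranges compare for split groups.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l|l}
$\GG$ & best of \cite{APS,MPP} & Theorem \ref{theorem:vanishing}\\ \hline
$\GL_n$, $\SL_n$ & $i\le (n-2)/2$ & $i\le n-2$\\
$\Sp_{2n}$, $\SO_{n,n+1}$, $\SO_{n,n}$ \ ($n\ge2$) & $i\le (n-2)/2$ & $i\le n-1$\\
$\mathrm{G}_2,\mathrm{F}_4,\mathrm{E}_6,\mathrm{E}_7,\mathrm{E}_8$ & $i\le 0,0,1,1,2$ & $i\le 1,3,5,6,7$
\end{tabular}
\end{center}
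The positive entries in the middle of the last row are stated without proof in a remark in \cite{MPP}.

\begin{remark}
Theorem 1.1 of \cite{APS} also provides a surjection onto the $i$th Steinberg homology of the classical group with $n=2i+1$. For $i\ge1$, Theorem \ref{theorem:vanishing} shows that this target is zero. In characteristic $2$, the group denoted $\SO_{n,n}(\Field)$ in \cite{APS} is the full orthogonal group. It is covered by Corollary \ref{corollary:normal} below.
\end{remark}

Theorem \ref{theorem:vanishing} has the following consequence for homology with constant coefficients. The equivariant homology appearing in it is the homology of the homotopy colimit of the classifying spaces of the proper standard parabolic subgroups.

\begin{corollary}\label{corollary:parabolic}
With the notation of Theorem \ref{theorem:vanishing}, the map $\HH_i^{\GG(\Field)}(\Tits_{\GG}(\Field);R)\to\HH_i(\GG(\Field);R)$ is bijective for $i\le 2r-2$ and surjective for $i=2r-1$.
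\end{corollary}

The motivation for \cite{APS} was a conjecture of Church--Farb--Putman \cite[Conjecture 2]{CFP}. By Borel--Serre duality, it is equivalent to
\begin{equation}\label{eqn:cfp}
\HH_i(\SL_n(\Z);\St_{\SL_n}(\Q;\Q))=0\quad\text{for } i\le n-2 .
\end{equation}
Deng \cite{Deng} has recently announced a proof of \eqref{eqn:cfp} using automorphic forms, while Br\"uck--Miller--Piterman \cite{BMP} have shown that its analogue fails for several Euclidean quadratic rings. Theorem \ref{theorem:vanishing} says that over a field the range in \eqref{eqn:cfp} holds with any coefficient ring and in every Lie type. It does not imply anything about arithmetic groups.

More was already known for $\GL_n$. Miller--Nagpal--Patzt \cite{MNP} reproved the range of \cite{APS} using Koszul duality, and Galatius--Kupers--Randal-Williams \cite{GKRWinfinite} obtained it for connected semi-local rings with infinite residue fields. For $\GL_n$ over a finite field, the latter authors \cite[\S 7]{GKRWfinite} computed the Steinberg homology from Quillen's calculation of the cohomology of $\GL_n(\F_q)$ and deduced a vanishing line of slope one. For $\GL_n$ over an infinite field with $R=\Q$, such a line should also follow from their results on $E_\infty$-homology \cite[Theorems A and B]{GKRWinfinite}; see also \cite{KRS}. We claim no novelty for Theorem \ref{theorem:vanishing} in these two cases.

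The proofs in \cite{APS,MPP} are inductions that rely on stabilization maps. Ours uses no induction on the rank and treats all root systems at once. Write $\St=\St_{\GG}(\Field;\Z)$, and for a simplex $\sigma$ of the building with $|\sigma|$ vertices let $\St_\sigma$ be the Steinberg module of its link. Restricting cycles to links gives a complex
\begin{equation}\label{eqn:square}
\St\otimes\St\longrightarrow\bigoplus_{|\sigma|=1}\St_\sigma\otimes\St_\sigma\longrightarrow\cdots\longrightarrow\bigoplus_{|\sigma|=r}\St_\sigma\otimes\St_\sigma ,
\end{equation}
which we place in homological degrees $r,r-1,\ldots,0$. We prove two things about it. The first is that $\HH_*(\GG(\Field);\St)$ is a direct summand of the homology of $\GG(\Field)$ with coefficients in \eqref{eqn:square}. The second is that \eqref{eqn:square} has homology only in degree $r$. For the latter, we filter the two tensor factors by apartments in two different ways, chosen so that each graded piece is the cochain complex of a single simplex.

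\begin{remark}
Several ingredients come from earlier work. As in \cite{APS,MPP}, we rely on Reeder's description of the restriction of $\St$ to a parabolic subgroup \cite{Reeder}. Tensoring $\St$ with a complex indexed by the simplices of the building is also the starting point of \cite{MPP}. The importance of $\St\otimes\St$ was discovered in \cite{GKRWinfinite}, and \cite{MPW} identifies it as the Koszul dual of the Steinberg monoid; see also \cite{CRR,ACKSS}. For $\GL_n$, restriction to links is the Steinberg coproduct studied in \cite{AMP,PalPayne}. Finally, two apartments that differ by a regular unipotent element share exactly one chamber. This is used for $\GL_n$ in the proof of \cite[Theorem C]{GKRWinfinite}, and it is the simplest case of the mechanism in \S\ref{section:double}.
\end{remark}

\paragraph{Outline.}
Notation is set up in \S\ref{section:background}. In \S\ref{section:reduction} we deduce a strengthening of Theorem \ref{theorem:vanishing} from two exactness statements. The filtration used to prove them is built in \S\ref{section:filtration}, and the proofs are completed in \S\ref{section:vanishing}. Theorem \ref{theorem:sharp} is proved in \S\ref{section:sharp}.

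\paragraph{Conventions.}
The empty set counts as a simplex of every simplicial complex, and a complex with no vertices has $\RH_{-1}=\RH^{-1}=\Z$. When $r=0$ we thus have $\St_{\GG}(\Field;R)=R$ and all our statements are trivial, so from now on $r\ge1$. Unadorned tensor products are over $\Z$ and carry diagonal actions.

\section{Background and notation}\label{section:background}

We recall the structure of $\GG(\Field)$ in \S\ref{section:roots}, describe the Steinberg modules of links in \S\ref{section:links}, and introduce coefficient systems in \S\ref{section:systems}. Throughout, we abbreviate $G=\GG(\Field)$ and $\Tits=\Tits_{\GG}(\Field)$ and $\St=\St_{\GG}(\Field;\Z)$. Note that $\St_{\GG}(\Field;R)=\St\otimes R$.

\subsection{Parabolic subgroups and root groups}\label{section:roots}

The facts recalled here can be found in \cite[\S 21]{Borel} and \cite[\S 2.1 and \S C.2]{CGP}.

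\paragraph{Simplices.}
A simplex of $\Tits$ is a \emph{chamber} if it has $r$ vertices and a \emph{panel} if it has $r-1$. Any two chambers are joined by a sequence of chambers in which consecutive ones share a panel. Each vertex has a type in $\{1,\ldots,r\}$, and each chamber has one vertex of each type. The group $G$ preserves types and is transitive on chambers, so the faces of one chamber are a set of representatives for the $G$-orbits of simplices.

Let $P_\sigma$ and $U_\sigma$ be the groups of $\Field$-points of the parabolic subgroup corresponding to $\sigma$ and of its unipotent radical. Thus $P_\sigma$ is the stabilizer of $\sigma$, and $P_\emptyset=G$ and $U_\emptyset=1$. We have
\begin{equation}\label{eqn:inclusions}
U_\sigma\subset U_\tau\subset P_\tau\subset P_\sigma\quad\text{for }\sigma\subset\tau .
\end{equation}
In particular, $U_\sigma$ fixes every simplex that contains $\sigma$.

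\paragraph{The standard apartment.}
Fix a maximal $\Field$-split torus $\mathbf S$, with relative root system $\Phi$ and Weyl group $W$. The coroots are cocharacters of $\mathbf S$, and they span an $r$-dimensional subspace $V$ of $X_*(\mathbf S)\otimes\mathbb R$. The root hyperplanes cut $V$ into relatively open simplicial cones. These are the simplices of an apartment $\Sigma\subset\Tits$, with $\{0\}$ corresponding to the empty simplex. Each root $\alpha$ has constant sign on each $\sigma\in\Sigma$, so expressions like $\alpha(\sigma)\le0$ make sense.

If $\lambda$ is a cocharacter in the cone $\sigma$, then $P_\sigma$ consists of the $g\in G$ for which $\lim_{t\to0}\lambda(t)g\lambda(t)^{-1}$ exists, and $U_\sigma$ consists of those for which this limit is $1$. The centralizer of $\lambda$ is a Levi factor $\mathbf L_\sigma$, and we set $L_\sigma=\mathbf L_\sigma(\Field)$.

\paragraph{Root groups.}
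Fix a chamber $c\in\Sigma$ and set $U=U_c$. Let $\alpha_1,\ldots,\alpha_N$ be the nondivisible roots that are positive on $c$, for the moment in any order. Let $X_j\subset U$ be the group of $\Field$-points of the root subgroup with Lie algebra $\mathfrak g_{\alpha_j}\oplus\mathfrak g_{2\alpha_j}$. We will use the following four facts.
\begin{compactenum}[\indent(F1)]
\item Each $X_j$ is nontrivial, and every $u\in U$ can be written uniquely as $u=u_1\cdots u_N$ with $u_j\in X_j$. We call the $u_j$ the \emph{coordinates} of $u$.
\item For $\sigma\in\Sigma$ and $u\in U$, we have
\begin{align*}
u\in P_\sigma&\iff u_j=1\text{ for all $j$ with }\alpha_j(\sigma)<0,\\
u\in U_\sigma&\iff u_j=1\text{ for all $j$ with }\alpha_j(\sigma)\le0 .
\end{align*}
Moreover, $U\cap P_\sigma=(U\cap L_\sigma)\ltimes(U\cap U_\sigma)$.
\item Every $U$-orbit of simplices of $\Tits$ contains exactly one simplex of $\Sigma$.
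\item For $\sigma\in\Sigma$, the link of $\sigma$ in $\Tits$ is the building of $\mathbf L_\sigma$, and its link in $\Sigma$ is the apartment of $\mathbf S$ in that building. The group $U\cap L_\sigma$ consists of the $\Field$-points of the unipotent radical of a minimal parabolic $\Field$-subgroup of $\mathbf L_\sigma$ containing $\mathbf S$.
\end{compactenum}
Fact (F3) is the Bruhat decomposition. Fact (F2) holds because the factorization in (F1) comes from an $\mathbf S$-equivariant isomorphism of varieties, so the limits above can be computed one coordinate at a time.

\begin{lemma}\label{lemma:order}
The roots $\alpha_1,\ldots,\alpha_N$ can be ordered so that the following holds for every $j$. If $u,v\in U$ and $v_i=1$ for all $i<j$, then $(uv)_i=u_i$ for all $i<j$ and $(uv)_j=u_jv_j$.
\end{lemma}

\begin{proof}
Choose $x$ in the cone $c$. No two of the $\alpha_j$ are proportional, so for a generic $y\in V$ the numbers $t_j=\alpha_j(y)/\alpha_j(x)$ are distinct. Order the roots so that $t_1<\cdots<t_N$, and let $\sigma_j$ be the cone containing $y-t_jx$. Then $\alpha_i(\sigma_j)$ has the same sign as $i-j$, so (F2) gives
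\[
X_jX_{j+1}\cdots X_N=U\cap P_{\sigma_j}\quad\text{and}\quad X_{j+1}\cdots X_N=U\cap U_{\sigma_j}.
\]
Hence $X_{j+1}\cdots X_N$ is a subgroup that is normalized by $X_j$. Write $u=u_1\cdots u_ju'$ and $v=v_jv'$ with $u'$ and $v'$ in this subgroup. The lemma follows from
\[
uv=u_1\cdots u_{j-1}\,(u_jv_j)\,(v_j^{-1}u'v_jv').\qedhere
\]
\end{proof}

We fix such an order for the rest of the paper.

\subsection{The Steinberg modules of links}\label{section:links}

For a simplex $\sigma$ of $\Tits$, let $\St_\sigma$ be the group of finite integral combinations $\sum n_b\,b$ of chambers $b\supset\sigma$ such that
\[
\sum_{b\supset\pi}n_b=0\quad\text{for every panel }\pi\supset\sigma .
\]
If simplices are oriented by the types of their vertices, this is the top reduced homology of the link of $\sigma$. Thus $\St_\emptyset=\St$, and $\St_b=\Z b$ for a chamber $b$. The group $P_\sigma$ acts on $\St_\sigma$, and its subgroup $U_\sigma$ acts trivially.

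For $\sigma\subset\tau$, discarding the chambers that do not contain $\tau$ defines a \emph{restriction map} $\St_\sigma\to\St_\tau$. We write $\rho_\tau\colon\St\to\St_\tau$ for the case $\sigma=\emptyset$. The fundamental class of $\Sigma$ is
\[
a=\sum_{w\in W}\det(w)\,wc\in\St .
\]
The group $U$ acts simply transitively on the apartments containing $c$, so the Solomon--Tits theorem takes the following form.

\begin{theorem}[{Solomon--Tits, \cite[Theorem 4.73]{AB}}]\label{theorem:solomontits}
The elements $ua$ with $u\in U$ form a basis of $\St$.
\end{theorem}

We need to know how this basis restricts to links.

\begin{lemma}\label{lemma:basis}
Let $\tau$ be a simplex of $\Tits$, let $\sigma$ be the simplex of $\Sigma$ in its $U$-orbit, and set $T_\tau=\{u\in U\mid u\sigma=\tau\}$.
\begin{compactenum}[\indent\rm 1.]
\item If $u\in U$ is not in $T_\tau$, then $\rho_\tau(ua)=0$.
\item If $u\in T_\tau$, then $\rho_\tau(ua)$ depends only on the coset $u(U\cap U_\sigma)$. These elements, one for each coset of $U\cap U_\sigma$ in $T_\tau$, form a basis of $\St_\tau$.
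\end{compactenum}
\end{lemma}

\begin{proof}
By (F3), the apartment $u\Sigma$ contains $\tau$ exactly when $u\in T_\tau$. This gives the first assertion. For the second, we translate by an element of $T_\tau$ and assume that $\tau=\sigma$. Then $T_\tau=(U\cap L_\sigma)\ltimes(U\cap U_\sigma)$, and $\rho_\sigma(ua)=u\rho_\sigma(a)$ for $u$ in this group. The factor $U\cap U_\sigma$ acts trivially on $\St_\sigma$. The element $\rho_\sigma(a)$ is a fundamental class of the link of $\sigma$ in $\Sigma$. By (F4) and Theorem \ref{theorem:solomontits} for $\mathbf L_\sigma$, its translates under $U\cap L_\sigma$ form a basis of $\St_\sigma$.
\end{proof}

The following consequence is a form of Reeder's theorem \cite[Proposition 1.1]{Reeder}.

\begin{corollary}\label{corollary:reeder}
Let $\sigma$ be a face of $c$. Then $\St$ is a free $\Z[U_\sigma]$-module, and $\rho_\sigma$ induces a $P_\sigma$-equivariant isomorphism from the coinvariants $(\St)_{U_\sigma}$ to $\St_\sigma$.
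\end{corollary}

\begin{proof}
We have $U_\sigma\subset U\subset P_\sigma$ by \eqref{eqn:inclusions}. In the bases of Theorem \ref{theorem:solomontits} and Lemma \ref{lemma:basis}, the map $\rho_\sigma$ is therefore the projection $\Z[U]\to\Z[U/U_\sigma]$.
\end{proof}

\subsection{Coefficient systems}\label{section:systems}

A \emph{system} $\cF$ is a functor from the poset of simplices of $\Tits$, including $\emptyset$, to abelian groups. It thus consists of groups $\cF_\sigma$ and compatible maps $\cF_\sigma\to\cF_\tau$ for $\sigma\subset\tau$, which we denote by $x\mapsto x|_\tau$. Tensor products of systems are formed simplex by simplex, and an abelian group is regarded as a constant system. A system is \emph{equivariant} if it comes with isomorphisms $g\colon\cF_\sigma\to\cF_{g\sigma}$ for $g\in G$ that are compatible with these maps and with multiplication in $G$.

Call $\cF$ \emph{finitely supported} if each $x\in\cF_\sigma$ has $x|_\tau\ne0$ for only finitely many $\tau$. This property passes to subsystems, to quotients, and to tensor products with arbitrary systems. A finitely supported system has a cochain complex, concentrated in degrees $0\le p\le r$, given by
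\[
\CC^p(\cF)=\bigoplus_{|\sigma|=p}\cF_\sigma,\qquad
\delta x=\sum_{\tau\supset\sigma,\ |\tau|=p+1}(-1)^{\epsilon(\sigma,\tau)}\,x|_\tau\quad(x\in\cF_\sigma).
\]
Here $\epsilon(\sigma,\tau)$ is the number of vertices of $\sigma$ whose type is smaller than that of the vertex of $\tau\setminus\sigma$. We write $\HH^p(\cF)$ for its cohomology. The functor $\CC^\bullet$ is exact. Since $G$ preserves types, it takes equivariant systems to complexes of $G$-modules.

Two kinds of finitely supported systems will be important.
\begin{compactitem}
\item The \emph{Steinberg system} $\cS$ has $\cS_\sigma=\St_\sigma$, with the restriction maps of \S\ref{section:links}. It is equivariant, and $\CC^\bullet(\cS\otimes\cS)$ is the complex \eqref{eqn:square}.
\item For a finite subcomplex $Y\subset\Tits$, the system $\Z_Y$ is the quotient of the constant system $\Z$ that equals $\Z$ on the simplices of $Y$ and $0$ elsewhere. We have
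\begin{equation}\label{eqn:zy}
\HH^p(\Z_Y)=\RH^{p-1}(Y;\Z)\quad\text{and}\quad\Z_Y\otimes\Z_{Y'}=\Z_{Y\cap Y'}.
\end{equation}
\end{compactitem}

\section{Reduction to exactness}\label{section:reduction}

In this section we derive a strengthening of Theorem \ref{theorem:vanishing} from the following two propositions, whose proofs are postponed to \S\ref{section:vanishing}.

\begin{proposition}\label{proposition:single}
We have $\HH^p(\cS)=0$ for $p\ne r$, and $\HH^r(\cS)\cong\Z$ with the trivial action of $G$.
\end{proposition}

\begin{proposition}\label{proposition:double}
We have $\HH^p(\cS\otimes\cS)=0$ for $p\ne0$.
\end{proposition}

The first is an instance of duality for Cohen--Macaulay complexes (compare \cite{WW}), and we prove it only because our buildings need not be locally finite. The second is the heart of the paper. Define
\[
K=\HH^0(\cS\otimes\cS)=\ker\Bigl(\St\otimes\St\longrightarrow\bigoplus_{|\sigma|=1}\St_\sigma\otimes\St_\sigma\Bigr).
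\]
As a subgroup of a free abelian group, $K$ is free abelian.

\begin{theorem}\label{theorem:summand}
Let $M$ be a $G$-module on which every $U_\sigma$ acts trivially. Then for all $i$, the group $\HH_i(G;\St\otimes M)$ is isomorphic to a direct summand of $\HH_{i-r}(G;K\otimes M)$. In particular, it is zero for $i<r$.
\end{theorem}

\begin{proof}[Proof, assuming Propositions \ref{proposition:single} and \ref{proposition:double}]
We will construct chain maps $D_1\to D_2\to D_3$ such that $D_1$ and $D_2$ compute the two groups in the statement and the composite is a quasi-isomorphism.

\medskip\noindent\textbf{Step 1: the complexes.}
For a nonempty set $X$, let $E(X)$ be the standard resolution of $\Z$ with $E_q(X)=\Z[X^{q+1}]$. It is functorial in $X$, and it is a free resolution over any group that acts freely on $X$. Define a chain complex $\cE$ of equivariant systems by
\[
\cE_\sigma=E(U_\sigma\backslash G).
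\]
For $\sigma\subset\tau$, the map $\cE_\sigma\to\cE_\tau$ comes from the inclusion $U_\sigma\subset U_\tau$. An element $g\in G$ acts by $U_\sigma x\mapsto gU_\sigma x=U_{g\sigma}\,gx$.

The projections $G\to U_\sigma\backslash G$ give an equivariant map from the constant system $E(G)$ to $\cE$. Likewise, the $\rho_\sigma$ give an equivariant map from the constant system $\St$ to $\cS$. We obtain maps
\[
E(G)\otimes\St\otimes\cS\otimes M\longrightarrow E(G)\otimes\cS\otimes\cS\otimes M\longrightarrow\cE\otimes\cS\otimes\cS\otimes M
\]
of chain complexes of finitely supported equivariant systems. Applying $\CC^\bullet$ and taking $G$-coinvariants turns these into maps of double complexes. Let $D_1\to D_2\to D_3$ be the resulting maps of total complexes, where the term with chain degree $q$ and cochain degree $p$ is placed in homological degree $q+r-p$.

\medskip\noindent\textbf{Step 2: the homology of $D_1$ and $D_2$.}
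We have
\[
D_1=\Tot\bigl(E(G)\otimes\St\otimes\CC^\bullet(\cS)\otimes M\bigr)_G,\qquad
D_2=\Tot\bigl(E(G)\otimes\CC^\bullet(\cS\otimes\cS)\otimes M\bigr)_G .
\]
By the two propositions, $\CC^\bullet(\cS)$ and $\CC^\bullet(\cS\otimes\cS)$ are bounded complexes of free abelian groups with free cohomology. Hence $\St\otimes\CC^\bullet(\cS)\otimes M$ has cohomology only for $p=r$, where it is $\St\otimes M$. Similarly, $\CC^\bullet(\cS\otimes\cS)\otimes M$ has cohomology only for $p=0$, where it is $K\otimes M$. The functors $(E_q(G)\otimes-)_G$ are exact, so
\[
\HH_i(D_1)\cong\HH_i(G;\St\otimes M)\quad\text{and}\quad\HH_i(D_2)\cong\HH_{i-r}(G;K\otimes M).
\]

\medskip\noindent\textbf{Step 3: the map $D_1\to D_3$ is a quasi-isomorphism.}
As only finitely many $p$ occur, it suffices to check this with $p$ fixed. For a finitely supported equivariant system $\cF$, we have
\[
\CC^p(\cF)_G=\bigoplus_{\sigma\subset c,\ |\sigma|=p}(\cF_\sigma)_{P_\sigma}.
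\]
So fix a face $\sigma$ of $c$, and set $Q=\St_\sigma\otimes M$. We must show that
\begin{equation}\label{eqn:column}
\bigl(E(G)\otimes\St\otimes Q\bigr)_{P_\sigma}\longrightarrow\bigl(E(U_\sigma\backslash G)\otimes\St_\sigma\otimes Q\bigr)_{P_\sigma}
\end{equation}
is a quasi-isomorphism. Let $L=P_\sigma/U_\sigma$. Since $U_\sigma$ acts trivially on $Q$, the map \eqref{eqn:column} is obtained by applying $(-\otimes Q)_L$ to
\begin{equation}\label{eqn:resolutions}
\bigl(E(G)\otimes\St\bigr)_{U_\sigma}\longrightarrow E(U_\sigma\backslash G)\otimes\St_\sigma .
\end{equation}

The group $P_\sigma$ acts freely on $G$ and $\St$ is free abelian, so $E(G)\otimes\St$ is a complex of free $\Z[P_\sigma]$-modules. The left side of \eqref{eqn:resolutions} is thus a complex of free $\Z[L]$-modules. Its homology is $\HH_*(U_\sigma;\St)$, so by Corollary \ref{corollary:reeder} it is a resolution of $\St_\sigma$. The right side is also a free $\Z[L]$-resolution of $\St_\sigma$, because $L$ acts freely on $U_\sigma\backslash G$. The map \eqref{eqn:resolutions} lifts the identity of $\St_\sigma$, so it is a $\Z[L]$-linear chain homotopy equivalence. Therefore \eqref{eqn:column} is a chain homotopy equivalence.

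\medskip
By Step 3, the map $\HH_i(D_1)\to\HH_i(D_2)$ has a left inverse. The theorem now follows from Step 2.
\end{proof}

\section{The apartment filtration}\label{section:filtration}

This section shows that $\cS$ is built from systems of the form $\Z_Y$, with each $Y$ an intersection of half-apartments. The construction depends on a base point $e\in U$, and the freedom to move $e$ will be essential.

Fix $e=e_1\cdots e_N\in U$. For each $j$, choose a well-ordering of $X_j$ whose least element is $e_j$. Order $U$ lexicographically: $u<v$ if $u_j<v_j$ for the first $j$ at which the coordinates differ. This is a well-ordering of $U$. For $u\in U$, define a subcomplex of $\Sigma$ by
\[
Y_e(u)=\{\sigma\in\Sigma\mid\alpha_j(\sigma)\le0\text{ for all $j$ with }u_j\ne e_j\}.
\]

\begin{lemma}\label{lemma:least}
Let $u\in U$ and $\sigma\in\Sigma$. Then $u$ is the least element of the coset $u(U\cap U_\sigma)$ if and only if $\sigma\in Y_e(u)$.
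\end{lemma}

\begin{proof}
Suppose first that $\sigma\notin Y_e(u)$. There is then a $j$ with $\alpha_j(\sigma)>0$ and $u_j\ne e_j$. By (F2), the element $v=u_j^{-1}e_j\in X_j$ lies in $U\cap U_\sigma$. By Lemma \ref{lemma:order}, the first $j-1$ coordinates of $uv$ agree with those of $u$, and $(uv)_j=e_j<u_j$. Thus $uv<u$.

Now suppose that $\sigma\in Y_e(u)$, and consider $v\in U\cap U_\sigma$ with $v\neq1$. Let $j$ be the first index with $v_j\ne1$. By (F2) we have $\alpha_j(\sigma)>0$, and hence $u_j=e_j$. Again the first $j-1$ coordinates of $uv$ agree with those of $u$, and this time $(uv)_j=e_jv_j>e_j=u_j$. Thus $uv>u$.
\end{proof}

For $u\in U$, define subsystems $\cS^{<u}\subset\cS^{\le u}\subset\cS$ by
\[
\cS^{<u}_\tau=\langle\rho_\tau(va)\mid v\in U,\ v<u\rangle\quad\text{and}\quad
\cS^{\le u}_\tau=\langle\rho_\tau(va)\mid v\in U,\ v\le u\rangle .
\]
Then $\cS^{<u}$ is the union of the $\cS^{\le v}$ with $v<u$. By Lemma \ref{lemma:basis}, the union of all the $\cS^{\le u}$ is $\cS$.

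\begin{lemma}\label{lemma:graded}
For every $u\in U$ and every simplex $\tau$, the groups $\cS^{<u}_\tau$ and $\cS^{\le u}_\tau$ are direct summands of $\St_\tau$. Moreover, $\cS^{\le u}/\cS^{<u}\cong\Z_{uY_e(u)}$.
\end{lemma}

\begin{proof}
Let $\sigma\in\Sigma$ and $T_\tau$ be as in Lemma \ref{lemma:basis}, so $\St_\tau$ has a basis indexed by the cosets of $U\cap U_\sigma$ in $T_\tau$. By that lemma, $\cS^{\le u}_\tau$ is spanned by the basis elements whose coset has least element at most $u$. Likewise, $\cS^{<u}_\tau$ is spanned by those whose coset has least element less than $u$. This proves the first assertion.

It also shows that $\cS^{\le u}_\tau/\cS^{<u}_\tau$ is zero unless $u\sigma=\tau$ and $u$ is the least element of $u(U\cap U_\sigma)$, in which case it is freely generated by $\rho_\tau(ua)$. By Lemma \ref{lemma:least} and (F3), this case occurs exactly when $\tau\in uY_e(u)$. The generators are all restrictions of the one element $ua$, so they define the desired isomorphism of systems.
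\end{proof}

We will use the filtration through the following criterion.

\begin{lemma}\label{lemma:criterion}
Let $\cF$ be any system, let $e\in U$, and let $p\in\Z$. If $\HH^p(\cF\otimes\Z_{uY_e(u)})=0$ for all $u\in U$, then $\HH^p(\cF\otimes\cS)=0$.
\end{lemma}

\begin{proof}
Set $C^{\le u}=\CC^\bullet(\cF\otimes\cS^{\le u})$ and $C^{<u}=\CC^\bullet(\cF\otimes\cS^{<u})$. By Lemma \ref{lemma:graded}, these are subcomplexes of $\CC^\bullet(\cF\otimes\cS)$, and
\[
C^{\le u}/C^{<u}\cong\CC^\bullet(\cF\otimes\Z_{uY_e(u)}).
\]
Suppose that $z\in\HH^p(\cF\otimes\cS)$ is nonzero. Since cochains are finite sums and $U$ is well-ordered, there is a least $u$ such that $z$ is represented by a cocycle in $C^{\le u}$. Our hypothesis implies that $\HH^p(C^{<u})\to\HH^p(C^{\le u})$ is onto, so $z$ is represented by a cocycle in $C^{<u}$. This cocycle is nonzero, so it lies in $C^{\le v}$ for some $v<u$. That contradicts the choice of $u$.
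\end{proof}

\section{Vanishing}\label{section:vanishing}

We prove Proposition \ref{proposition:single} in \S\ref{section:single} and Proposition \ref{proposition:double} in \S\ref{section:double}. The vanishing theorem and its corollaries are then deduced in \S\ref{section:theproof}.

\subsection{The Steinberg system}\label{section:single}

\begin{proof}[Proof of Proposition \ref{proposition:single}]
We apply Lemma \ref{lemma:criterion} with $\cF=\Z$ and $e=1$. The complex $Y_1(1)=\Sigma$ is an $(r-1)$-sphere. For $u\ne1$, the complex $Y_1(u)$ is homeomorphic to the space of rays in a closed convex cone $C\subset V$ that is defined by a nonempty set of inequalities $\alpha_j\le0$. If $x$ lies in the open cone $c$, then $-x\in C$ and $x\notin C$. It follows that $C\setminus\{0\}$ is star-shaped about $-x$, so $Y_1(u)$ is contractible. By \eqref{eqn:zy}, in all cases $\HH^p(\Z_{uY_1(u)})=0$ for $p\ne r$. Therefore $\HH^p(\cS)=0$ for $p\ne r$.

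The group $\CC^r(\cS)$ is free abelian on the chambers. The image of $\CC^{r-1}(\cS)$ in it is spanned by the differences $b-b'$ of chambers that share a panel. Any two chambers are joined by a sequence of such steps, so summing coefficients gives a $G$-invariant isomorphism $\HH^r(\cS)\cong\Z$.
\end{proof}

\subsection{Its tensor square}\label{section:double}

Using (F1), fix an element $e\in U$ with
\[
e_j\ne1\quad\text{for all }1\le j\le N .
\]
The graded pieces of the filtrations based at $1$ and at $e$ meet in the simplest possible way.

\begin{lemma}\label{lemma:simplex}
For all $u,v\in U$, the complex $Y_1(u)\cap vY_e(v)$ consists of the faces of a single, possibly empty, simplex.
\end{lemma}

\begin{proof}
Call this complex $Y$. It is contained in $\Sigma$. Consider $\tau\in\Sigma$. By (F3), we have $\tau\in vY_e(v)$ if and only if $v$ fixes $\tau$ and $\tau\in Y_e(v)$. By (F2), the element $v$ fixes $\tau$ if and only if $\alpha_j(\tau)\ge0$ for all $j$ with $v_j\ne1$. So $Y$ consists of the $\tau\in\Sigma$ that satisfy
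\begin{equation}\label{eqn:inequalities}
\begin{aligned}
\alpha_j(\tau)&\le0&&\text{for all $j$ with $u_j\ne1$ or $v_j\ne e_j$},\\
\alpha_j(\tau)&\ge0&&\text{for all $j$ with $v_j\ne1$}.
\end{aligned}
\end{equation}
Since $e_j\ne1$, the coordinate $v_j$ cannot equal both $e_j$ and $1$. Every $j$ therefore occurs in at least one line of \eqref{eqn:inequalities}, and no root takes both positive and negative values on $Y$.

Choose a point $x_\tau$ in each of the finitely many cones $\tau\in Y$, and let $\mu\in\Sigma$ be the cone containing $\sum_\tau x_\tau$. This sum satisfies the inequalities \eqref{eqn:inequalities}, so $\mu\in Y$. If $\tau\in Y$ and $\alpha_j(\tau)\ne0$, then $\alpha_j(\mu)$ has the same sign as $\alpha_j(\tau)$, because there is no cancellation in $\sum_\tau\alpha_j(x_\tau)$. This says that every $\tau\in Y$ is a face of $\mu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:double}]
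Fix $p\ge1$ and $u\in U$. A nonempty simplex is contractible, and the empty simplex has reduced cohomology only in degree $-1$. Hence Lemma \ref{lemma:simplex} and \eqref{eqn:zy} give
\[
\HH^p(\Z_{Y_1(u)}\otimes\Z_{vY_e(v)})=\RH^{p-1}(Y_1(u)\cap vY_e(v);\Z)=0\quad\text{for all }v\in U .
\]
Lemma \ref{lemma:criterion} with $\cF=\Z_{Y_1(u)}$ and base point $e$ now shows that $\HH^p(\Z_{Y_1(u)}\otimes\cS)=0$. Since $\cS$ is equivariant, we can translate by $u$ and exchange the two factors to get
\[
\HH^p(\cS\otimes\Z_{uY_1(u)})=0 .
\]
This holds for all $u\in U$. A second application of Lemma \ref{lemma:criterion}, with $\cF=\cS$ and base point $1$, gives $\HH^p(\cS\otimes\cS)=0$.
\end{proof}

\subsection{The proof of Theorem \ref{theorem:vanishing}}\label{section:theproof}

Both propositions of \S\ref{section:reduction} are now proved, and with them Theorem \ref{theorem:summand}.

\begin{proof}[Proof of Theorem \ref{theorem:vanishing}]
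Apply Theorem \ref{theorem:summand} to the trivial module $M=R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:parabolic}]
The reduced homology of $\Tits$ is concentrated in degree $r-1$, so there is a long exact sequence
\[
\cdots\to\HH_{i-r+1}(G;\St\otimes R)\to\HH_i^G(\Tits;R)\to\HH_i(G;R)\to\HH_{i-r}(G;\St\otimes R)\to\cdots .
\]
The last term shown vanishes for $i\le2r-1$, and the first vanishes for $i\le2r-2$.
\end{proof}

Allowing nontrivial $M$ lets us change the group. Let $G^+$ be the normal subgroup of $G$ generated by the $U_\sigma$.

\begin{corollary}\label{corollary:normal}
Let $\Gamma$ be a group that contains $G^+$ as a normal subgroup and acts on $\St$, extending the action of $G^+$. Then $\HH_i(\Gamma;\St\otimes R)=0$ for all $i<r$ and all commutative rings $R$.
\end{corollary}

\begin{proof}
By Shapiro's lemma, $\HH_i(G^+;\St\otimes R)\cong\HH_i(G;\St\otimes R[G/G^+])$. This vanishes for $i<r$ by Theorem \ref{theorem:summand}. Now apply the Hochschild--Serre spectral sequence for $G^+\lhd\Gamma$.
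\end{proof}

\begin{remark}
The only structure we used is that recalled in \S\ref{section:roots}, namely the action on the building, the inclusions \eqref{eqn:inclusions} and (F1)--(F4), together with the Solomon--Tits theorem. All of this is available for $\GL_n(D)$ over an arbitrary division ring $D$, with the $X_j$ the groups of upper triangular elementary matrices. So the Steinberg homology of $\GL_n(D)$ also vanishes in degrees $i\le n-2$.
\end{remark}

\section{Nonvanishing in degree equal to the rank}\label{section:sharp}

It remains to prove Theorem \ref{theorem:sharp}. Let $\beta_1,\ldots,\beta_r$ be the simple roots determined by $c$, and let $m_i=\dim\mathfrak g_{\beta_i}$. Define
\begin{equation}\label{eqn:d}
d(\GG)=|W|\cdot m_1\cdots m_r\cdot\det\bigl(\langle\beta_i,\beta_j^\vee\rangle\bigr)_{i,j}.
\end{equation}
The last factor is the determinant of the Cartan matrix, so $d(\GG)$ is a positive integer.

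\begin{lemma}\label{lemma:class}
Let $R$ be a commutative ring in which $d(\GG)\ne0$. Suppose that there are a homomorphism $\nu\colon\Field^\times\to(R,+)$ and an element $t\in\Field^\times$ with $\nu(t)=1$. Then $\HH_r(G;\St\otimes R)\ne0$.
\end{lemma}

\begin{proof}
Set $B=P_c$. Let $\Lambda\cong\Z^r$ be the lattice spanned by the $\beta_j^\vee$, which is stable under $W$, and let $[\Lambda]\in\HH_r(\Lambda;R)\cong R$ be its fundamental class. Define $f\colon\Lambda\to\mathbf S(\Field)\subset B$ by $f(\lambda)=\lambda(t)$. The image of $f$ fixes every simplex of $\Sigma$, so it fixes $a$. Hence $f$ and the map $R\to\St\otimes R$ taking $1$ to $a$ carry $[\Lambda]$ to a class $z\in\HH_r(G;\St\otimes R)$. We will show that $z\neq0$.

The module $\St$ lies in the free abelian group $\Z[G/B]$ on the chambers. With Shapiro's lemma, this gives a map
\[
\phi\colon\HH_r(G;\St\otimes R)\longrightarrow\HH_r(G;R[G/B])\cong\HH_r(B;R).
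\]
To compute $\phi(z)$, we treat the terms of $a=\sum_w\det(w)\,wc$ separately. Let $n\in G$ be an element of the normalizer of $\mathbf S$ that represents $w$. Inner automorphisms act trivially on homology \cite[Proposition III.8.1]{Brown}, so the pairs $(f,\ 1\mapsto wc)$ and $(n^{-1}fn,\ 1\mapsto c)$ induce the same map $\HH_r(\Lambda;R)\to\HH_r(G;R[G/B])$. We have $n^{-1}fn=f\circ w^{-1}$, and $w^{-1}$ multiplies $[\Lambda]$ by $\det(w)$. Therefore
\[
\phi(z)=\sum_{w\in W}\det(w)^2\,f_*[\Lambda]=|W|\,f_*[\Lambda].
\]

The group $L_c$ centralizes $\mathbf S$, so it acts on each weight space $\mathfrak g_{\beta_i}$. Let $\chi_i\colon B\to\Field^\times$ be the projection $B\to L_c$ followed by the determinant of this action. The homomorphism $\nu\circ\chi_i$ is a class in $\HH^1(B;R)$, and
\[
(\nu\circ\chi_i)(f(\beta_j^\vee))=m_i\langle\beta_i,\beta_j^\vee\rangle .
\]
The cup product of these $r$ classes thus evaluates on $f_*[\Lambda]$ to $\pm\det(m_i\langle\beta_i,\beta_j^\vee\rangle)$. It evaluates on $\phi(z)$ to $\pm d(\GG)$, which is nonzero in $R$.
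\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:sharp}]
We have $\HH_{r-1}(G;\St)=0$ by Theorem \ref{theorem:vanishing}, so the universal coefficient theorem gives
\[
\HH_r(G;\St\otimes R)\cong\HH_r(G;\St)\otimes R .
\]
It is therefore enough to apply Lemma \ref{lemma:class} to a suitable $R$. If $\Field$ is not algebraic over a finite field, then $\Field^\times$ contains an element $t$ of infinite order. Take $R=\Q$. Since $\Q$ is divisible, the assignment $t\mapsto1$ extends to a homomorphism $\nu\colon\Field^\times\to\Q$. If $\Field=\F_q$ and $q-1$ does not divide $d(\GG)$, take $R=\Z/(q-1)$ and let $\nu\colon\F_q^\times\to R$ be an isomorphism.
\end{proof}

\begin{remark}
Some hypothesis on $\Field$ is needed in Theorem \ref{theorem:sharp}. For $G=\SL_2(\F_2)\cong S_3$, we have $\HH_2(G;\Z)=0$, and $\HH_1(B;\Z)\to\HH_1(G;\Z)$ is an isomorphism. The exact sequence $0\to\St\to\Z[G/B]\to\Z\to0$ then gives $\HH_1(G;\St)=0$. We have not determined the first nonzero degree for the fields that Theorem \ref{theorem:sharp} leaves out.
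\end{remark}

\end{document}
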